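# Parallel Laplacian solvers in logarithmic depth

Claude

*Autonomous unpublished manuscript*

**Abstract.** Sachdeva and Zhao solve a Laplacian system with $n$ vertices and $m$ edges to constant accuracy in $O(m\log^3 n\log\log n)$ work and $O(\log^2 n\log\log n)$ depth. We give two faster algorithms for arbitrary positive weights. The first has nearly linear work and depth $O(\log n)$, which is optimal on a CREW PRAM. The second has work $m\log^{o(1)}n$ and depth $\log^{1+o(1)}n$, with the error bounded in expectation. With work $m\log^{1+o(1)}n$ it succeeds with high probability. All bounds include preprocessing.

## 1. Introduction

Let $L$ be the Laplacian of a connected graph with $n$ vertices, $m$ edges and positive weights, and let $b\perp\mathbf 1$. A vector $x$ is an *$\epsilon$-solution* of $Lx=b$ if
$$\|x-L^+b\|_L\le\epsilon\|L^+b\|_L,\qquad\text{where }\|y\|_L^2=y^\top Ly .$$
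As in [SZ], we measure work and depth on a randomized CREW PRAM. "With high probability" (w.h.p.) means with probability at least $1-n^{-c}$ for any prescribed constant $c$. We write $A=(1\pm\delta)B$ for $(1-\delta)B\preceq A\preceq(1+\delta)B$.

### Previous results

Peng and Spielman [PS] gave the first solver with nearly linear work and polylogarithmic depth. For constant $\epsilon$, the best bounds known to us are the following.

| Reference | Work | Depth |
|---|---|---|
| Lee–Peng–Spielman [LPS] with [KPPS], as quoted in [SZ] | $O(m\log^2n+n\log^4n\log\log n)$ | $O(\log^6n\,(\log\log n)^4)$ |
| Sachdeva–Zhao [SZ, Theorem 1.1] | $O(m\log^3n\log\log n)$ | $O(\log^2n\log\log n)$ |
| Sachdeva–Zhao [SZ, Theorem 1.2] | $O((m+n\log^5n)\log n\log\log n)$ | $O(\log^2n\log\log n)$ |
| Jambulapati–Sidford [JS], error in expectation | $m(\log\log n)^{O(1)}$ | sequential |

For general $\epsilon$, the bounds of [SZ] and [JS] are multiplied by $\log(1/\epsilon)$.

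Later parallel solvers [BK, BZ] use repeated sparsification, and one call to the sparsifier of [BZ] already has depth $O(\log^2n\log^*n)$. Even with preprocessing ignored, the factorizations of [LPS, KLP+] have $O(\log n)$ levels of logarithmic depth each.

### New results

Throughout, $0<\delta,\epsilon\le1/2$.

**Theorem 1 (optimal depth).** In $m(\delta^{-1}\log n)^{O(1)}$ work and $O(\log(n/\delta))$ depth one can construct a symmetric linear operator $W$ such that $W=(1\pm\delta)L^+$ w.h.p. It can be applied to a vector within the same bounds. Consequently, an $\epsilon$-solution can be found w.h.p.:

- (a) in $m\log^{O(1)}n\cdot\log(1/\epsilon)$ work and $O\big(\log n\cdot\big(1+\frac{\log(1/\epsilon)}{\log\log n}\big)\big)$ depth;
- (b) for any fixed $\gamma>0$, in $O(m^{1+\gamma}\log(1/\epsilon))$ work and $O(\log(n/\epsilon))$ depth.

**Theorem 2 (almost optimal work and depth).** There is a function
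$$\chi=\exp\Big(O\big(\sqrt{\log\log n}\,(\log\log\log n)^2\big)\Big)=\log^{o(1)}n$$
such that, in depth $\chi\log n\log(1/\epsilon)$, one can compute:

- (a) a vector $x$ with $\mathbb E\|x-L^+b\|_L^2\le\epsilon^2\|L^+b\|_L^2$, using $m\chi\log(1/\epsilon)$ work;
- (b) an $\epsilon$-solution w.h.p., using $m\chi\log(n/\epsilon)$ work.

There is an absolute constant $C_0$ such that, if $m\ge n\log^{C_0}n$, then $\chi$ can be replaced by $O(1)$ in the work and by $O(\log\log n)$ in the depth.

**Comparison.** Theorem 2(b) has the same guarantee as the main theorem of [SZ], Theorem 1.1. It lowers the work by a factor of at least $\log^{2-o(1)}n$ and the depth by a factor of $\log^{1-o(1)}n$. Theorem 2(a) has the error guarantee of [JS] and matches that sequential running time up to a factor $\log^{o(1)}n$. Theorem 1 reaches depth $O(\log n)$, at the price of a larger power of $\log n$ in the work.

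In one regime we improve only the depth. Suppose high probability is required, $\log(1/\epsilon)=\log^{o(1)}n$, and $\log^{5-o(1)}n\le m/n<\log^{C_0}n$. Then [SZ, Theorem 1.2] may use less work by a factor $\log^{o(1)}n$. Our results are asymptotic, and the constants are large.

**Optimality of the depth.** Computing the OR of $N$ bits needs depth $\Omega(\log N)$ on a CREW PRAM, even with randomization [CDR, DKR]. Take a path whose $i$-th edge has resistance $1$ if bit $i$ is set and $1/(10N)$ otherwise. Let $b$ send unit current from one end to the other. A $\frac12$-solution gives $b^\top x$, which is the total resistance up to a factor $1\pm\frac12$, and this determines the OR. So depth $\Omega(\log n)$ is necessary.

**Methods.** Theorem 1 repeatedly raises a random walk matrix to a power, following [PS], and samples each power by the path sampling of [CCL+, JKPS]. The main observation is that no separate sparsification is needed. Taking the $t$-th power divides effective resistances by $t$, up to an additive constant, and this cancels the factor $t$ by which paths get longer. Leverage scores therefore stay small, as they do under elimination in [KS, SZ]. Because our walk is doubly stochastic, degrees also stay polylogarithmic. This gives $O(\log n/\log\log n)$ levels of depth $O(\log\log n)$ each.

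Theorem 2 shrinks the graph by a polylogarithmic factor and then calls Theorem 1. A dimension-free moment bound removes the usual $\log n$ oversampling from the shrinking step.

## 2. Preliminaries

**Model.** Arithmetic is exact. Arithmetic operations, comparisons, square roots, reading a binary exponent, and drawing a uniform random number or index have unit cost. A routine that would exceed its resource bound is aborted and returns $0$.

Graphs may have parallel edges, and loops are discarded. Graphs are stored as adjacency arrays in which the two copies of each edge point to each other. Building this form from an edge list costs one sort, which is within the bounds of Theorems 1 and 2(b).

We use the following primitives on $N$ items, all of depth $O(\log N)$:

- prefix sums, with $O(N)$ work;
- sorting [Col], maximum spanning trees [CHL], Euler tours, and tables for constant-time range maxima, with $O(N\log N)$ work.

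**Notation.** We regard $L$ as positive definite on potentials modulo constants and write $L^{-1}$. Concretely, in Section 3 we restrict to $\mathbf 1^\perp$. Elsewhere we fix a ground vertex $g$ and delete its row and column.

The weighted degree of $v$ is $d_v$. For $e=uv$ put $\partial_e=\mathbf 1_u-\mathbf 1_v$. The effective resistance $R(u,v)=R(e)=\partial_e^\top L^{-1}\partial_e$ is a metric. The *leverage* of an edge is $w_eR(e)\le1$, and the leverages sum to the number of vertices minus one.

For $A\succ0$ and an index set $K$, let $[A_K^{-1}]$ be the inverse of the principal submatrix $A_K$, padded with zeros. Then $[A_K^{-1}]A$ is the $A$-orthogonal projection onto $\mathbb R^K$. Hence $[A_K^{-1}]$ increases with $K$ and is at most $A^{-1}$.

**Matrix Chernoff bound** [Tro]. Let $Y_i\succeq0$ be independent $N\times N$ random matrices with $\sum_i\mathbb EY_i=A\succ0$ and $Y_i\preceq\alpha A$. For $0<\eta<1$, we have $\sum_iY_i=(1\pm\eta)A$ except with probability at most $2Ne^{-\eta^2/(3\alpha)}$.

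## 3. Powering without sparsification

**Proposition 3.** Suppose a connected graph has $N\le n^{O(1)}$ vertices, at most three edges at each vertex, and weights within a ratio of $(n/\delta)^{O(1)}$. Then the operator $W$ of Theorem 1 can be built and applied in $N(\delta^{-1}\log n)^{O(1)}$ work and $O(\log(n/\delta))$ depth.

For a large constant $C$, set
$$k=\lceil C\delta^{-1}\log(n/\delta)\rceil,\qquad s=k^7,\qquad\eta=k^{-2}.$$
Call a connected graph *$(\alpha,\Delta)$-good* if:

- every weighted degree is at most $1/2$, and every edge weight is at most $1/s$;
- every leverage is at most $\alpha$;
- every vertex meets at most $\Delta$ edges.

For such a graph, $P=I-L$ is symmetric and doubly stochastic, and $0\preceq P\preceq I$. A step of $P$ from $v$ crosses each incident edge $e$ with probability $w_e$, and stays at $v$ with probability $1-d_v$.

### 3.1 Sampling one power

**Sample$(G,t)$**, for $1\le t\le k$. Independently for every edge $e=uv$:

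1. Choose $i$ uniformly from $\{0,\dots,t-1\}$.
2. Take $i$ steps of $P$ from $u$ and $t-1-i$ steps from $v$. Together with $e$, these form a walk $\omega$ of $t$ steps.
3. Let $\rho(\omega)$ be the sum of $1/w_f$ over all edge traversals $f$ in $\omega$. Output an edge of weight $t/\rho(\omega)$ between the ends of $\omega$.

Let $\tilde L_t$ be the Laplacian of the output.

**Lemma 4.** Let $G$ be $(\alpha,\Delta)$-good with $\alpha\le k^{-5}$ and $\Delta\le ks$. Except with probability $Ne^{-\Omega(k)}$:

1. $\tilde L_t=(1\pm\eta)(I-P^t)$;
2. every leverage in the output is at most $(\alpha+2k^{-6})/(1-\eta)$;
3. every vertex meets at most $\Delta+s/2$ output edges.

*Proof.* For a directed $t$-step walk $\omega$, let $\mu(\omega)$ be the product of its step probabilities. This is invariant under reversal. Let $\partial_\omega$ be the difference of the indicator vectors of its ends. Then
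$$I-P^t=\tfrac12\sum_\omega\mu(\omega)\,\partial_\omega\partial_\omega^\top .$$

Orient each edge at random, which does not change the law of the output. If $\omega$ traverses $e$ at step $i+1$, then $e$ chooses $i$ and generates $\omega$ with probability $\mu(\omega)/(2tw_e)$. Summing over the edge traversals of $\omega$, the expected number of copies of $\omega$ is $\mu(\omega)\rho(\omega)/(2t)$. Each copy has weight $t/\rho(\omega)$, and walks that traverse no edge have $\partial_\omega=0$. Hence $\mathbb E\tilde L_t=I-P^t$.

For $0<\lambda\le1$ we have $(1-\lambda)^t\le1/(1+t\lambda)$. Therefore
$$1-(1-\lambda)^t\ge\frac{t\lambda}{1+t\lambda},\qquad\text{and so}\qquad(I-P^t)^{-1}\preceq\tfrac1tL^{-1}+I. \tag{1}$$
The triangle inequality for resistances gives $\partial_\omega^\top L^{-1}\partial_\omega\le\alpha\rho(\omega)$. Every sampled walk has $\rho(\omega)\ge s$. Thus
$$\frac t{\rho(\omega)}\,\partial_\omega^\top(I-P^t)^{-1}\partial_\omega\le\frac t{\rho(\omega)}\Big(\frac{\alpha\rho(\omega)}t+2\Big)\le\alpha+2k^{-6}. \tag{2}$$
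The right side is at most $2k^{-5}$. The matrix Chernoff bound gives claim 1 with failure probability $2Ne^{-k/6}$. Claim 2 follows from claim 1 and (2).

The number of walk ends at $v$ is a sum of independent variables in $[0,2]$, one for each edge of $G$. Let $\deg u$ be the number of edges at $u$. Since $P$ is doubly stochastic, the mean of this sum is
$$\sum_u\deg u\cdot\frac1t\sum_{i<t}(P^i)_{uv}\le\Delta .$$
Its variance is at most $2\Delta\le2ks$. By Bernstein's inequality it exceeds $\Delta+s/2$ with probability $e^{-\Omega(s/k)}$. This proves claim 3. ∎

The next lemma runs all the walks in depth $O(\log k)$. Using stationarity to decide how many walk segments to prepare at each vertex is an idea from [LMOS].

**Lemma 5.** Under the hypotheses of Lemma 4, Sample$(G,t)$ can be carried out in $Nk^{O(1)}$ work and $O(\log k)$ depth, except with probability $Ne^{-\Omega(k)}$.

*Proof.* Each vertex owns $k^{O(1)}$ processors and memory cells at fixed addresses. For each time $0\le h\le k$, give each vertex $q_h=(k+h)s$ *slots*. Every slot independently draws one step of $P$ from its vertex.

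Since $P$ is doubly stochastic, the number of time-$h$ slots that step to $v$ has mean $q_h$. It exceeds $q_{h+1}=q_h+s$ with probability $e^{-\Omega(s/k)}$. We abort if such an overflow occurs anywhere.

Vertex $v$ inspects its own slots and, across each incident edge, the slots of its neighbour. With a prefix sum it numbers the time-$h$ slots that step to $v$. It links the $i$-th of these to its own $i$-th slot for time $h+1$. This is done for all $v$ and $h$ at once.

The links form disjoint paths. The slot that a path occupies at time $h$ depends only on draws at earlier times, and different paths occupy different slots. So the paths starting at time $0$ are independent random walks. Formally, this holds for the process that creates fresh slots on overflow, and that process agrees with ours when there is no overflow.

Each vertex starts $q_0=ks\ge\Delta$ walks, enough for one per incident edge. By pointer jumping, every slot learns the start of its path and the resistance accumulated so far. The slot where a walk is to stop reports to the edge that started the walk. Each new edge is stored in its two stopping slots, and each vertex packs its new edges with a local prefix sum. All lists and arrays involved have size $k^{O(1)}$, and all writes are exclusive. ∎

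### 3.2 The chain

Scale the input so that its largest weight is $1/6$, and split each edge into $s$ equal parallel edges. The result $G_0$ is $(1/s,3s)$-good.

To form $G_{j+1}$, run Sample$(G_j,k)$, divide all weights by $4$, and split each edge of weight $w$ into $\lceil sw\rceil$ equal parallel edges. Let $L_j$ be the Laplacian of $G_j$ and $P_j=I-L_j$. When Lemma 4 applies and succeeds,
$$L_{j+1}=(1\pm\eta)\tfrac14(I-P_j^k). \tag{3}$$
The weighted degrees of $G_{j+1}$ are then at most $(1+\eta)/4\le1/2$. So splitting adds at most $s/2$ edges at each vertex.

By induction, w.h.p. for all $j\le k/10$ the graph $G_j$ is $(\alpha_j,(j+3)s)$-good, where
$$\alpha_j\le(1-\eta)^{-j}(2j+1)k^{-6}\le k^{-5}.$$
So the hypotheses of Lemma 4 continue to hold.

Let $\lambda_j$ be the least eigenvalue of $L_j$ on $\mathbf 1^\perp$. Then $\lambda_0\ge(n/\delta)^{-O(1)}$. By (1) and (3), $\lambda_{j+1}\ge\frac1{10}\min(k\lambda_j,1)$. Hence $\lambda_J\ge1/10$ for some
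$$J=O\big(1+\log(n/\delta)/\log k\big)$$
that can be fixed in advance. For large $C$ we have $J\le k/10$.

### 3.3 The operator

Fix a level and omit its index. Define
$$Q=\frac1k\sum_{t=0}^{k-1}P^t,\qquad Z=\sum_{t=0}^{k-1}\frac{k-1-t}kP^t,\qquad M=k(I-P^k)^{-1}.$$
These matrices commute, $LZ=I-Q$, and $LQ=M^{-1}$. Therefore
$$L^{-1}=Z+QMQ. \tag{4}$$

Run Sample$(G,t)$ in parallel for all $1\le t<k$. Obtain $\tilde Q$ and $\tilde Z$ by replacing each such $P^t$ by $I-\tilde L_t$. These matrices are symmetric and preserve $\mathbf 1^\perp$. Set
$$W_J=\tilde Z_J,\qquad W_j=\tilde Z_j+\tfrac k4\,\tilde Q_jW_{j+1}\tilde Q_j\quad(j<J).$$

*Proof of Proposition 3.* By a union bound, w.h.p. all calls to Sample succeed. Let $E_t=\tilde L_t-(I-P^t)$. Then $\pm E_t\preceq\eta(I-P^t)\preceq\eta(I-P^k)$, which gives
$$\|E_t\|\le\eta,\qquad\|E_tM^{1/2}\|\le\eta\sqrt k .$$
Put $U=L^{1/2}QM^{1/2}$ and $\tilde U=L^{1/2}\tilde QM^{1/2}$. Since $L\preceq I$ and $UU^\top=Q\preceq I$,
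$$\|L^{1/2}(\tilde Z-Z)L^{1/2}\|\le1/k,\qquad\|U\|\le1,\qquad\|\tilde U-U\|\le1/k .$$

Let $e_j=\|L_j^{1/2}W_jL_j^{1/2}-I\|$. On $\mathbf 1^\perp$ we have $\|Q_J\|\le1/(k\lambda_J)\le10/k$. Since $L_JZ_J=I-Q_J$, this gives $e_J\le11/k$.

Suppose $e_{j+1}\le1$. By (3), $\frac k4W_{j+1}=M^{1/2}(I+\Theta)M^{1/2}$ with $\|\Theta\|\le e_{j+1}+4\eta$. By (4),
$$e_j\le\frac1k+\|\tilde U\tilde U^\top-UU^\top\|+\|\tilde U\|^2\|\Theta\|\le e_{j+1}+O(1/k).$$
Thus $e_0=O((J+1)/k)\le\delta$ for large $C$. We take $W=W_0$, after undoing the initial scaling.

By Lemma 5, each level is built in $Nk^{O(1)}$ work and $O(\log k)$ depth. It is applied within the same bounds, because all degrees are $k^{O(1)}$. Applying $W_j$ calls $W_{j+1}$ once. The total depth is $O((J+1)\log k)=O(\log(n/\delta))$. ∎

## 4. Arbitrary degrees and weights

Merge parallel edges, so that $m\le n^2$.

### 4.1 Degrees

Replace each vertex by a path with one vertex for each incident edge. Give the path edges weight $2m^2w_{\max}/\delta$. Place each demand on the first vertex of its path, and read the potential there.

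By Thomson's principle, $b^\top L^{-1}b$ is the least energy $\sum_ef_e^2/w_e$ of a flow routing $b$. A flow in the new graph restricts to a flow in the old graph with no greater energy.

Conversely, an old flow $f$ extends to the new graph with at most $\|f\|_1$ on each of the fewer than $2m$ path edges. Since $\|f\|_1^2\le mw_{\max}\sum_ef_e^2/w_e$, its energy grows by a factor of at most $1+\delta$.

So the two inverse forms agree within a factor $1+\delta$. The new graph has $2m$ vertices and maximum degree three. Proposition 3 therefore extends to all graphs with weight ratio $(n/\delta)^{O(1)}$, at a cost of $(\delta^{-1}\log n)^{O(1)}$ work per edge.

### 4.2 Weights

Separating weight scales is a standard technique; see [CKP+]. We need a version that treats all scales simultaneously.

Let $T$ be a maximum spanning tree rooted at $g$. Use the coordinates $y_e=\sqrt{w_e}\,\partial_e^\top x$ for $e\in T$. In these coordinates $L$ becomes
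$$A=\sum_{h\in E}a_ha_h^\top,$$
where $a_h(e)=\pm\sqrt{w_h/w_e}$ if $e$ is on the tree path of $h$, and $a_h(e)=0$ otherwise. Every edge $e$ on that path has $w_e\ge w_h$. Consequently, for $e,f\in T$,
$$I\preceq A\preceq n^3I,\qquad|A_{ef}|\le m\sqrt{w_e/w_f},\qquad|(A^{-1})_{ef}|\le\sqrt{w_e/w_f}. \tag{5}$$
The last bound holds because $(A^{-1})_{ef}=\sqrt{w_ew_f}\,\partial_f^\top L^{-1}\partial_e$, and a unit electrical flow sends at most one unit through $f$.

Let $\Gamma$ be the least power of two that is at least $(n/\delta)^{10}$. An edge has *class* $j\in\mathbb Z$ if its weight lies in $[\Gamma^j,\Gamma^{j+1})$. Let $T_j$ be the set of tree edges of class $j$, and let $K_j=T_j\cup T_{j+1}$. The next lemma is an approximate form of the clique–separator formula for Gaussian graphical models.

**Lemma 6.** We have
$$\sum_j[A_{T_j}^{-1}]\preceq\sum_j[A_{K_j}^{-1}]\preceq6A^{-1}, \tag{6}$$
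$$\sum_j[A_{K_j}^{-1}]-\sum_j[A_{T_j}^{-1}]=(1\pm O(\delta))A^{-1}. \tag{7}$$

*Proof.* The first inequality in (6) holds because $T_j\subseteq K_j$. For the second, let $j$ range over one residue class modulo $3$, and put $K=\bigcup_jK_j$. By (5), the entries of $A_K$ between different sets $K_j$ are at most $m/\sqrt\Gamma$ in absolute value. They form a matrix of norm at most $1$. Since $A_{K_j}\succeq I$, we get $A_K\preceq2\bigoplus_jA_{K_j}$. Hence $\sum_j[A_{K_j}^{-1}]\preceq2[A_K^{-1}]\preceq2A^{-1}$. Summing over the three residues proves (6).

Let $Y$ be $A^{-1}$ with all entries between classes at distance at least two set to zero. By (5), $\|Y-A^{-1}\|\le n/\sqrt\Gamma$ and $A^{-1}\succeq n^{-3}I$. So $Y=(1\pm\delta)A^{-1}$. Put $\hat A=Y^{-1}$, and use the inner product that $\hat A$ defines.

Let $V_j$ be the space of vectors supported on classes $\ge j$. Let $N_j$ be the orthogonal complement of $V_{j+1}$ in $V_j$. If $y\in N_j$, then $\hat Ay$ is supported on classes $\le j$. So $y=Y\hat Ay$ is supported on classes $\le j+1$, and thus $N_j\subseteq\mathbb R^{K_j}$.

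By counting dimensions, $N_j$ is the orthogonal complement of $\mathbb R^{T_{j+1}}$ in $\mathbb R^{K_j}$. The projections onto the spaces $N_j$ sum to the identity, so
$$Y=\sum_j\big([\hat A_{K_j}^{-1}]-[\hat A_{T_{j+1}}^{-1}]\big).$$
Each padded inverse here is within $1\pm\delta$ of the corresponding one for $A$. By (6), replacing $\hat A$ by $A$ changes the sum by at most $12\delta A^{-1}$ in either direction. This proves (7). ∎

*Proof of Theorem 1.* Let $K$ be a nonempty set of the form $T_j$ or $K_j$. In tree coordinates, $A_K$ is the Laplacian of the graph obtained by contracting $T\setminus K$.

In that graph, edges of class above $j+1$ are loops. Edges of class below $j-1$ contribute a matrix of norm at most $mn/\Gamma\le\delta$ to $A_K\succeq I$, and we delete them. The remaining graph $G_K$ is connected, has weight ratio at most $\Gamma^3$, and represents $A_K$ within $1\pm\delta$. Each edge of $G$ occurs in at most six of these graphs.

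To construct the graphs $G_K$, sort the edges by class. An endpoint $u$ belongs to the contracted vertex named by the deepest edge of $K$ on its root path, or to the root if there is no such edge. View the edges of $K$ as pairs of brackets in an Euler tour of $T$. We need the innermost pair enclosing $u$. Sorting and prefix sums give all nesting depths, and a binary search among the opening brackets of the relevant depth finds the pair. This takes $O(m\log n)$ work and $O(\log n)$ depth in total.

Apply Section 4.1 to all $G_K$ in parallel, and substitute the resulting operators into (7). By (6), the total error is $O(\delta)$. Changes between vertex and tree coordinates require only edge differences, sums at vertices, subtree sums and root-path sums, all of depth $O(\log n)$. Rescaling $\delta$ by a constant gives $W$.

Finally, the iteration $x\leftarrow x+W(b-Lx)$ multiplies the $L$-norm of the error by at most $\delta$. Take $\delta=1/\log n$ for (a). For (b), take $\delta=n^{-\gamma'}$ with a sufficiently small constant $\gamma'>0$. ∎

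The proof uses $n$ only as an upper bound on the number of vertices. Below we apply Theorem 1 to smaller graphs with the same parameter $n$.

## 5. Tools for reducing the work

From now on $n$ is the number of vertices of the original input and is assumed large. Put $\ell=\lceil\log\log n\rceil$. Every graph below has at most $n$ vertices and $n^3$ edges.

A *weak solver* is a randomized procedure with worst-case resource bounds that, for each right-hand side, returns a $\frac12$-solution with probability at least $\frac12$.

**Lemma 7.** Using $O(\log(1/\epsilon))$ successive independent calls to a weak solver, one obtains $x$ with $\mathbb E\|x-L^{-1}b\|_L^2\le\epsilon^2\|L^{-1}b\|_L^2$. The overhead per call is linear work and $O(\log n)$ depth.

*Proof.* Start from $x=0$ and call the solver on the current residual. Accept the correction only if it lowers
$$x^\top Lx-2b^\top x=\|x-L^{-1}b\|_L^2-\|L^{-1}b\|_L^2 .$$
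Each call multiplies the expected squared error by at most $\frac12\cdot\frac14+\frac12=\frac58$. ∎

### 5.1 Graphs with few vertices

The next lemma combines uniform sampling [CLM+] with resistance embeddings [SS]. A sequential linear-time solver for this regime appears in [KLP].

**Lemma 8.** There is a constant $C_0$ with the following property. For $\bar m\le n^3$, connected graphs with at most $\bar m$ edges and $N\le\bar m/\log^{C_0}n$ vertices have a weak solver with $O(\bar m)$ work and $O(\ell\log n)$ depth.

*Proof.* Choose $c\ge1$ so that Theorem 1 with $\delta=0.1$ costs $O(\log^cn)$ work per edge. Put $p=\log^{-c-1}n$ and $C_0=4c+7$.

*Step 1: a uniform sample.* Form $H$ by keeping each edge independently with probability $p$, at its original weight. Add a spanning star centred at $g$ with weights $w_{\min}/N^2$. All resistances in $G$ are at most $N/w_{\min}$, so the Laplacian of the star is at most $L$. Thus $L_H\preceq2L$ and $R_G\le2R_H$.

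The variable $\xi_e=w_eR_{H-e}(e)$ is independent of whether $e$ is kept. If $e$ is kept, its leverage in $H$ is $\xi_e/(1+\xi_e)$. Hence $p\sum_e\mathbb E[\xi_e/(1+\xi_e)]\le N$. Since $\min(1,w_eR_H(e))\le2\xi_e/(1+\xi_e)$,
$$\mathbb E\sum_e\min(1,w_eR_H(e))\le2N/p. \tag{8}$$

*Step 2: an embedding.* Build $W=(1\pm0.1)L_H^{-1}$ by Theorem 1. If $B_H$ is the weighted incidence matrix of $H$, then $\|B_HW(\mathbf 1_u-\mathbf 1_v)\|_2^2=\Theta(R_H(u,v))$.

A scaled random sign matrix with $d=O(\log n)$ rows preserves all these distances within a constant factor w.h.p. [Ach]. So $d$ parallel applications of $W$ give, after scaling, points $z_v\in\mathbb R^d$ such that w.h.p.
$$R_G(u,v)\le\|z_u-z_v\|_1^2\le O(\log n)\,R_H(u,v)\quad\text{for all }u,v. \tag{9}$$
If $H$ has $O(p\bar m)$ edges, this takes $O(\bar m)$ work.

*Step 3: estimating distances in constant time.* Sort the points in each coordinate. Give each gap between consecutive distinct values a *priority*, equal to its length divided by an independent uniform number in $(0,1)$. Let $D(u,v)$ be the largest priority of a gap separating $u$ from $v$. The lengths of these gaps sum to $\|z_u-z_v\|_1$, so
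$$\Pr[D(u,v)>t]\le\|z_u-z_v\|_1/t,\qquad\Pr[D(u,v)\le t]\le e^{-\|z_u-z_v\|_1/t}.$$

Put $\hat R=(C'D\log n)^2$ for a large constant $C'$. Given (9), w.h.p. $\hat R\ge R_G$ for all pairs. For each pair, $\hat R\le O(p^{-2}\log^3n)R_H$ with probability at least $1-p$. Restricting to the event (9) and using (8),
$$\mathbb E\sum_e\min(1,w_e\hat R(e))\le p\bar m+O(Np^{-3}\log^3n)=O(p\bar m). \tag{10}$$

To evaluate $D$, consider the gaps in decreasing order of priority. Each vertex has an implicit bit string that records its side of each gap. Then $D(u,v)$ is the priority at the first position where the two strings differ. That position can be found by $d$ range-maximum queries, in $O(d)$ work and $O(\log d)$ depth.

We can therefore sort the vertices lexicographically in $O(N\log^2n)$ work and $O(\ell\log n)$ depth. After that, $D(u,v)$ is the maximum of $D$ over consecutive pairs between $u$ and $v$. This is a single range-maximum query, so all values $\hat R(e)$ take $O(\bar m)$ work.

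*Step 4: solving.* Keep each edge independently with probability $p_e=\min(1,C'w_e\hat R(e)\log n)$, and give it weight $w_e/p_e$. By the matrix Chernoff bound, the sampled Laplacian is $(1\pm0.1)L$ w.h.p. By (10), its expected size is $O(\bar m/\log^cn)$. Theorem 1 applied to it gives $W'=(1\pm\frac14)L^{-1}$. Return $W'b$.

Abort if either sample is more than ten times larger than the bound on its expected size. By Markov's inequality, the total failure probability is at most $0.2+o(1)$. ∎

### 5.2 Sampling without the factor $\log n$

Preconditioning with a sample that is accurate only in expectation goes back to [CKM+]. Our version rests on the following moment bound. Its proof uses the creation–annihilation decomposition familiar from noncommutative Khintchine inequalities; compare [Buc].

**Lemma 9.** Let $X_i$ be finitely many independent, finitely valued, symmetric random matrices. Suppose $\mathbb EX_i=0$, $\|X_i\|\le\alpha$ and $\sum_i\mathbb EX_i^2\preceq\alpha I$. Let $Y=Y_0+\sum_iX_i$, where $Y_0$ is fixed. For every integer $1\le q\le1/\alpha$ and every fixed vector $v$,
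$$\mathbb E\|Y^qv\|^2\le\big(\|Y_0\|+3\sqrt{q\alpha}\big)^{2q}\|v\|^2 .$$

*Proof.* Give vector-valued functions of $(X_i)$ the inner product $\langle f,h\rangle=\mathbb E[f^\top h]$ and the corresponding norm. Let $E_i$ average over $X_i$, and let $D_i=1-E_i$. Say that $f$ has *degree at most $q$* if it is a sum of functions that each depend on at most $q$ variables.

In the orthogonal Efron–Stein decomposition $f=\sum_Sf_S$, we have $D_if=\sum_{S\ni i}f_S$. So, for $f$ of degree at most $q$,
$$\sum_i\|D_if\|^2\le q\|f\|^2 .$$
By independence and Jensen's inequality,
$$\sum_i\|X_iE_if\|^2\le\sum_i\mathbb E\big[f^\top(\mathbb EX_i^2)f\big]\le\alpha\|f\|^2 .$$

Put $X=\sum_iX_i$, and note that $\langle E_ih,X_iE_if\rangle=0$. For $f$ and $h$ of degree at most $q$, Cauchy–Schwarz gives
$$\begin{aligned}\langle h,Xf\rangle&=\sum_i\big(\langle D_ih,X_iE_if\rangle+\langle X_iE_ih,D_if\rangle+\langle D_ih,X_iD_if\rangle\big)\\&\le(2\sqrt{q\alpha}+q\alpha)\|f\|\,\|h\|.\end{aligned}$$

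If $f$ has degree less than $q$, we may take $h=Xf$. This gives $\|Yf\|\le(\|Y_0\|+3\sqrt{q\alpha})\|f\|$. Apply this to $f=v,Yv,\dots,Y^{q-1}v$. ∎

A *labelled graph* has a label $\rho_e\ge R(e)$ on every edge. Put $\sigma(G)=\sum_ew_e\rho_e$.

**Lemma 10.** Let $S$ be the Laplacian of a labelled graph, and let $H$ be a Laplacian with $S/\Lambda\preceq H\preceq S/1000$. Put $q=\lceil\log_2\Lambda\rceil$ and $\alpha=10^{-6}/(9q)$. Keep each edge independently with probability $p_e=\min(1,w_e\rho_e/\alpha)$, at weight $w_e/p_e$. Let $\tilde S$ be the sampled Laplacian plus $H$.

Then for each fixed $b$, with probability at least $0.9$, every $\frac1{20\Lambda}$-solution of $\tilde Sx=b$ is a $\frac1{10}$-solution of $Sx=b$.

*Proof.* Let $a_e=\sqrt{w_e}\,S^{-1/2}\partial_e$, so that $\sum_ea_ea_e^\top=I$ and $\|a_e\|^2\le w_e\rho_e$. Write $S^{-1/2}\tilde SS^{-1/2}=I+Y$. Then $Y=Y_0+\sum_eX_e$, where
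$$Y_0=S^{-1/2}HS^{-1/2},\qquad X_e=\big(\mathbf 1[e\text{ kept}]/p_e-1\big)a_ea_e^\top .$$
If $p_e=1$, then $X_e=0$. Otherwise $\|X_e\|\le\alpha$ and $\mathbb EX_e^2\preceq\alpha a_ea_e^\top$. So Lemma 9 applies, with $\|Y_0\|+3\sqrt{q\alpha}\le0.002$.

Every eigenvalue $y$ of $Y$ satisfies $1+y\ge1/\Lambda$. Treating the cases $y\ge-\frac12$ and $y<-\frac12$ separately gives
$$\Big(\frac y{1+y}\Big)^2\le4y^2+\Lambda^2(2y)^{2q}.$$
Put $v=S^{-1/2}b$. Lemma 9 with exponents $1$ and $q$ yields
$$\mathbb E\|\tilde S^{-1}b-S^{-1}b\|_S^2=\mathbb E\|Y(I+Y)^{-1}v\|^2\le\big(4\cdot0.002^2+0.008^{2q}\big)\|v\|^2\le10^{-4}\|v\|^2 .$$
By Markov's inequality, $\|\tilde S^{-1}b-S^{-1}b\|_S\le\|v\|/20$ with probability at least $0.9$.

Finally, $S\preceq\Lambda\tilde S$. So a $\frac1{20\Lambda}$-solution $x$ for $\tilde S$ satisfies
$$\|x-\tilde S^{-1}b\|_S\le\frac{\sqrt\Lambda}{20\Lambda}\|b\|_{\tilde S^{-1}}\le\frac{\|v\|}{20}.$$
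Adding the two errors proves the lemma. ∎

## 6. One round of elimination

We eliminate a diagonally dominant block, as in [LPS, SZ]. As in [KLP+], expanders keep the Schur complement sparse. We also keep track of labels, so that Lemma 10 can later undo most of the growth in the number of edges.

**Lemma 11.** Let $c$ and $p$ be probability vectors with $N$ entries in total, and let $0<\theta\le\frac12$. There is a coupling $\kappa$ of $c$ and $p$, given as a list of $N\theta^{-O(1)}$ weighted pairs, such that for all real vectors $\xi,\zeta$,
$$\mathbb E_{(i,j)\sim\kappa}(\xi_i-\zeta_j)^2=(1\pm\theta)\,\mathbb E_{(i,j)\sim c\times p}(\xi_i-\zeta_j)^2 .$$
It can be computed deterministically in $N\theta^{-O(1)}\log N$ work and $O(\log(N/\theta))$ depth.

*Proof.* Round $N$ up to a square. As in the alias method, distribute $c$ over $N$ cells of capacity $1/N$. Put each item of mass at most $1/N$ in a cell of its own. Pour the other items, in order, into the remaining room, using prefix sums and binary search. The room in a cell meets at most two large items, so each cell holds at most three items. Do the same for $p$.

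The explicit Margulis–Gabber–Galil graph on $N$ vertices is 8-regular, and its nontrivial eigenvalues have absolute value at most $5\sqrt2$ [HLW, Section 8]. A suitable $O(\log(1/\theta))$-th power has degree $\theta^{-O(1)}$ and normalized nontrivial eigenvalues at most $\theta$ in absolute value.

Choose a uniformly random directed edge of this power. Then independently choose an item of $c$ from its first cell and an item of $p$ from its second, each in proportion to its mass there. This defines $\kappa$, and its marginals are exactly $c$ and $p$.

The covariance of $\xi_i$ and $\zeta_j$ under $\kappa$ equals the covariance of their cell averages. Its absolute value is therefore at most $\theta\sqrt{\operatorname{Var}\xi\operatorname{Var}\zeta}$. The two expectations in the lemma differ by twice this covariance, hence by at most
$$\theta(\operatorname{Var}\xi+\operatorname{Var}\zeta)\le\theta\,\mathbb E_{c\times p}(\xi_i-\zeta_j)^2 .\qquad∎$$

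Fix $\Delta=\log^{C_0+2}n$. Call $F\subseteq V\setminus\{g\}$ *admissible* if every $v\in F$ meets at most $\Delta$ edges and sends at least half of its weighted degree to $\bar F=V\setminus F$.

Let $\Psi z$ be the harmonic extension of a potential $z$ on $\bar F$. The Schur complement onto $\bar F$ is $S=\Psi^\top L\Psi$. It is a Laplacian, it preserves effective resistances within $\bar F$, and
$$L^{-1}=[L_F^{-1}]+\Psi S^{-1}\Psi^\top. \tag{11}$$

**Lemma 12.** There is $B=\exp(O(\log^2\ell))$ with the following property. Given a labelled graph $G=(V,E)$ and an admissible set $F$, one can deterministically compute a labelled graph $G'$ on $\bar F$, with Laplacian $L'$, such that
$$L'=(1\pm1/\ell)S,\qquad\sigma(G')\le\frac{\sigma(G)}{1-1/\ell},\qquad|E(G')|\le B|E| .$$
The work is $O(B|E|)$ and the depth is $\ell^{O(1)}\log n$.

*Proof.* A *terminal walk* is a directed walk of positive length whose ends are in $\bar F$ and whose interior is in $F$. Let $\mu(\omega)$ be the product of its edge weights divided by the product of the weighted degrees of its interior vertices, counted with multiplicity. The walk expansion of the Schur complement [SZ, Lemma 3.7] states that
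$$z^\top Sz=\tfrac12\sum_\omega\mu(\omega)\big(z_{\mathrm{start}(\omega)}-z_{\mathrm{end}(\omega)}\big)^2. \tag{12}$$

*Truncation.* Let $\tau\ge0$ be the hitting time of $\bar F$ for the random walk that leaves $v$ along $e$ with probability $w_e/d_v$. Admissibility gives $\Pr_v[\tau=i]\le2^{1-i}$.

Consider the terminal walks that take $i$ steps, then cross $e$ from $u$ to $v$, and then take $j$ more steps. Their total weight is $w_e\Pr_u[\tau=i]\Pr_v[\tau=j]$. Write $\rho(\omega)$ for the sum of the labels along $\omega$. Summing over $i$, $j$ and directed edges gives
$$\tfrac12\sum_\omega\mu(\omega)\rho(\omega)=\sigma(G). \tag{13}$$

Let $x=\Psi z$. By Cauchy–Schwarz along each walk, the walks of length $h$ contribute to (12) at most
$$h\sum_{e=uv}w_e(x_u-x_v)^2\sum_{i+j=h-1}2^{2-i-j}=h^22^{3-h}\,z^\top Sz .$$
So for some $t^*=O(\log\ell)$, the walks longer than $t^*$ contribute at most $z^\top Sz/(4\ell)$.

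*An ideal process.* For $1\le t\le t^*$ compute $\phi_t(v)=\Pr_v[\tau\le t^*-t]$, using $t^*$ matrix–vector products. A *token* has an origin, a position, a mass and a label.

At time $1$, each directed edge $e=(a,v)$ with $a\in\bar F$ creates a token with origin $a$, position $v$, mass $w_e\phi_1(v)/2$ and label $\rho_e$. Tokens in $\bar F$ stay where they are. At time $t<t^*$, a token at $v\in F$ splits along the edges $e=vu$ in the proportions
$$p_e=\frac{w_e\,\phi_{t+1}(u)}{d_v\,\phi_t(v)},$$
which sum to one. Each piece adds $\rho_e$ to its label, and pieces of mass zero are dropped.

The factors $\phi$ telescope. So at time $t^*$ there is one token for each terminal walk $\omega$ of length at most $t^*$, with mass $\mu(\omega)/2$ and label $\rho(\omega)$.

*The actual process.* At each $v\in F$, the ideal process pairs tokens with edges by the product of two distributions: the normalized token masses and $(p_e)$. We use the coupling of Lemma 11 instead, with $\theta=1/(8\ell t^*)$.

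Fix $z$. Run the actual process up to time $t$ and the ideal process afterwards. Let $\Phi_t$ be the resulting sum over final tokens of mass times $(z_{\rm origin}-z_{\rm position})^2$.

Suppose the ideal continuation after crossing $e$ at this step ends at a vertex whose $z$-value has mean $\zeta_e$ and variance $s_e$. Then a unit of mass with origin $a$ sent along $e$ contributes $(z_a-\zeta_e)^2+s_e$. The coupling preserves the total of the first term within $1\pm\theta$, and the total of the second exactly. Hence $\Phi_{t+1}=(1\pm\theta)\Phi_t$.

The sum of mass times final label depends only on the marginals of each coupling. It is therefore unchanged, and by (13) it is at most $\sigma(G)$.

Turn each final token into an edge between its origin and its position, with weight equal to its mass. The two error estimates give $L'=(1\pm1/\ell)S$.

The label of a token from $a$ to $a'$ is a sum of labels along a walk. So it is at least $R_G(a,a')\ge(1-1/\ell)R_{G'}(a,a')$. Dividing all labels by $1-1/\ell$ makes them valid for $G'$.

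*Cost.* One step turns $N$ tokens into at most $\ell^{O(1)}(N+2|E|)$ tokens. So there are at most $\ell^{O(t^*)}|E|$ tokens in all.

No global sort is needed. Only vertices of $F$ split tokens. Each has at most $\Delta$ edges, so by induction it holds at most $(\Delta\ell)^{O(t^*)}$ tokens. It sorts the new tokens by outgoing edge, at a cost of $O(t^*\log(\Delta\ell))=\ell^{O(1)}$ per token. It writes each count to the other copy of the edge. One global prefix sum then gives the destination addresses.

Each token records its walk. To enter a new edge in the array of its origin, send a copy backwards along the walk in the same way. At its final position the tokens are already grouped by incoming edge. The copies passing through a vertex of $F$ are descendants of tokens it held, so there are again $(\Delta\ell)^{O(t^*)}$ of them. The stated bounds follow. ∎

For $v\in F$, let $\pi(v)$ be the other end of its heaviest edge to $\bar F$. For $v\in\bar F$, let $\pi(v)=v$. Define $(\Pi z)_v=z_{\pi(v)}$.

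**Lemma 13.** In the setting of Lemma 12:

1. $\frac12L'\preceq\Pi^\top L\Pi\preceq10\Delta L'$.
2. There are linear maps $Z$ and $\tilde\Psi$ with the following property. If $z$ is a $\beta$-solution of $L'z=\tilde\Psi^\top b$ with $\beta\le1$, then $Zb+\tilde\Psi z$ is a $(\beta+O(1/\ell))$-solution of $Lx=b$. These maps and their transposes can be applied in $O(\ell|E|)$ work and $O(\ell\log n)$ depth.

*Proof.* Let $x=\Psi z$. The vector $\Pi z-x$ is supported on $F$, so it is $L$-orthogonal to $x$. The edges $v\pi(v)$ for $v\in F$ are distinct and have weight at least $d_v/(2\Delta)$. Therefore
$$\|\Pi z-x\|_L^2\le2\sum_{v\in F}d_v(x_v-x_{\pi(v)})^2\le4\Delta\|x\|_L^2 .$$
Thus $S\preceq\Pi^\top L\Pi\preceq5\Delta S$, which gives claim 1.

Write $L_F=D-A$, with $D$ its diagonal. Admissibility gives $\|D^{-1/2}AD^{-1/2}\|\le\frac12$. Let $Z=\sum_{t<h}(D^{-1}A)^tD^{-1}$, padded with zeros. Then $Z=(1\pm2^{-h})[L_F^{-1}]$, so
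$$\|L^{1/2}(Z-[L_F^{-1}])L^{1/2}\|\le2^{-h}.$$
Choose $h=O(\ell)$ with $2^{-h}\sqrt{5\Delta}\le1/\ell$.

We have $\Psi=(I-[L_F^{-1}]L)\Pi$. Define $\tilde\Psi=(I-ZL)\Pi$. The map $U=L^{1/2}\Psi S^{-1/2}$ is an isometry, and $\tilde U=L^{1/2}\tilde\Psi S^{-1/2}$ satisfies $\|\tilde U-U\|\le1/\ell$.

Put $v=L^{-1/2}b$. Since $L'=(1\pm1/\ell)S$, the hypothesis on $z$ gives
$$\|S^{1/2}z-U^\top v\|\le(\beta+O(1/\ell))\|v\|.$$
By (11), $v=L^{1/2}[L_F^{-1}]L^{1/2}v+UU^\top v$. On the other hand,
$$L^{1/2}(Zb+\tilde\Psi z)=L^{1/2}ZL^{1/2}v+\tilde US^{1/2}z .$$
Comparing the two expressions term by term proves claim 2. ∎

## 7. Proof of Theorem 2

**Parameters.** Put $r=\lceil\sqrt\ell\,\rceil$ and $\nu=1+2m\log n/\Delta$. For a large constant $C_1$, a *level-$i$ graph* is a connected graph containing $g$ with at most
$$N_i=\max(0.9^{ri}n,\,20\nu)\ \text{ vertices}\qquad\text{and}\qquad m_i=m(C_1\ell^2)^i\ \text{ edges}.$$
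The input is a level-$0$ graph. By the choice of $\Delta$, and since $m\ge n-1$, there is $i^*=O(\sqrt\ell)$ with $N_{i^*}\le m/\log^{C_0}n$. For large $n$,
$$m_{i^*}B^r=m\exp\big(O(\sqrt\ell\log^2\ell)\big)\le m\log n. \tag{14}$$

Lemma 8, with $\bar m=m_{i^*}$, gives a weak solver for level $i^*$. We now build a weak solver for level $i<i^*$ from one for level $i+1$. A graph consisting of $g$ alone needs no solving.

**Step 1: eliminate.** Let $G_0$ be the given graph and $b_0$ the right-hand side. Use the labels $\rho_e=1/w_e$, so that $\sigma(G_0)\le m_i$. For $j=0,\dots,r-1$:

1. Call a vertex of $G_j$ *eligible* if it is not $g$ and meets at most $\Delta$ edges. Mark each eligible vertex independently with probability $1/4$.
2. Let $F$ consist of the marked vertices that send at most half of their weighted degree to marked vertices. This set is admissible.
3. Obtain $G_{j+1}$ from Lemma 12, and put $b_{j+1}=\tilde\Psi_j^\top b_j$.

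By (14), each $G_j$ has at most $m\log n$ edges. So at most $\nu$ of its vertices are ineligible. By Markov's inequality, each eligible vertex lies in $F$ with probability at least $1/8$.

Let $n_j$ be the number of vertices of $G_j$. Then $\mathbb E[n_{j+1}-\nu\mid G_j]\le\frac78(n_j-\nu)$, and hence $\mathbb En_r\le(7/8)^rN_i+\nu$. So for large $n$, with probability at least $0.9$,
$$n_r\le\max\big(20(7/8)^rN_i,\,20\nu\big)\le N_{i+1}.$$
Also $\sigma(G_r)\le(1-1/\ell)^{-r}m_i\le2m_i$.

**Step 2: sample.** Let $L_j$ be the Laplacian of $G_j$, and put $\Pi=\Pi_0\cdots\Pi_{r-1}$. The matrix $\Pi^\top L_0\Pi$ is the Laplacian of $G_0$ with vertices merged by the maps $\pi$, so this graph has at most $m_i$ edges. Its adjacency arrays are obtained by appending the array of $v$ to that of $\pi(v)$ in each round. This needs only a count written across the edge $v\pi(v)$ and prefix sums.

Define
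$$H=\frac{\Pi^\top L_0\Pi}{1000(10\Delta)^r},\qquad\Lambda=1000(20\Delta)^r .$$
Applying Lemma 13(1) $r$ times gives $L_r/\Lambda\preceq H\preceq L_r/1000$. Moreover $\log\Lambda=O(\ell^2)$.

Apply Lemma 10 to $S=L_r$ and $H$, and note that $b_r$ is fixed before this sampling. The expected number of edges of $\tilde S$ is at most $m_i+\sigma(G_r)/\alpha=O(\ell^2m_i)$. So $\tilde S$ has at most $m_{i+1}$ edges with probability at least $0.9$. It is connected because it contains $H$. Abort if it is not a level-$(i+1)$ graph.

**Step 3: recurse and lift.** By Lemma 7 and Markov's inequality, $O(\log\Lambda)=O(\ell^2)$ calls to the level-$(i+1)$ solver give a $\frac1{20\Lambda}$-solution of $\tilde Sx=b_r$ with probability at least $0.9$. On the event of Lemma 10, this is a $\frac1{10}$-solution of $L_rx=b_r$.

Lift it through the $r$ rounds by Lemma 13(2). The relative error for $L_0x=b_0$ is at most $\frac1{10}+O(r/\ell)\le\frac12$.

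There are four ways to fail: too many vertices, too many edges, failure of the event in Lemma 10, and failure of the recursive solve. Each has probability at most $0.1$. So we have a weak solver for level $i$.

**Cost.** One call at level $0$ generates
$$O(\ell^2)^{\,i^*}=\exp\big(O(\sqrt\ell\log\ell)\big)$$
calls in total. Apart from its recursive calls, each uses $m_{i^*}B^r\ell^{O(1)}$ work and $\ell^{O(1)}\log n$ depth. By (14), the level-$0$ solver has work $m\chi$ and depth $\chi\log n$, with $\chi=\exp(O(\sqrt\ell\log^2\ell))$. Lemma 7 now gives part (a).

For part (b), run $\lceil c\log n/\log(1/\epsilon)\rceil$ independent copies of (a) in parallel, each with accuracy $\epsilon^2$. Return the result that minimizes $x^\top Lx-2b^\top x$. By Markov's inequality, each copy fails to be an $\epsilon$-solution with probability at most $\epsilon^2$. So all copies fail with probability at most $n^{-2c}$. The work is $O(m\chi\log(n/\epsilon))$.

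If $m\ge n\log^{C_0}n$, use Lemma 8 directly as the weak solver. This gives the last assertion of the theorem. ∎
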